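\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qtr}{\Q^{\mathrm{tr}}}
\newcommand{\Qcm}{\Q^{\mathrm{cm}}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\palg}{\pi^{\mathrm{alg}}}
\newcommand{\pred}{\pi^{\mathrm{red}}}
\newcommand{\pun}{\pi^{\mathrm{un}}}
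\newcommand{\pet}{\pi^{\text{\rm\'et}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{A comparison of real local systems on conjugate varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which automorphisms $\sigma$ of $\CC$ preserve the real representation theory of the fundamental groups of all smooth projective varieties. The real pro-algebraic completion is preserved exactly when $\sigma$ fixes the totally real algebraic numbers; its reductive quotient and the Bohr compactification are preserved exactly when $\sigma$ acts on the roots of unity by $\pm1$. The proof rests on the Hodge--Riemann relations for arbitrary semisimple local systems. It follows that conjugate varieties can have non-isomorphic fundamental groups and equivalent real schematic homotopy types.
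\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{Motivation and goal of the paper}

Let $X$ be a smooth projective complex variety, and let $\sigma$ be an automorphism of the field $\CC$. Applying $\sigma$ to the equations of $X$ gives the conjugate variety $X^\sigma$. The groups $\pi_1(X)$ and $\pi_1(X^\sigma)$ have the same finite quotients, but they need not be isomorphic.

Between a discrete group and its profinite completion lie the completions that record its linear representations. Over $\R$, the largest of these is the pro-algebraic completion, Tannaka dual to the category of real local systems. It determines the pro-reductive completion, the Malcev completion and the Bohr compactification, which record the semisimple, the unipotent and the unitary representations. A real structure on a local system is a transcendental datum, and $\sigma$ does not preserve $\R$ in general. So there is no evident functor between real local systems on $X$ and on $X^\sigma$.

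The goal of this paper is to decide, for each of these four completions, which automorphisms $\sigma$ preserve it for every $X$. Two different answers occur.

\subsection*{History and previous work}

The first conjugate varieties with non-isomorphic fundamental groups are due to Serre \cite{Ser64}. Milne--Suh \cite{MS10} found many more among Shimura varieties, using superrigidity. For the discrete group, the question of which $\sigma$ can occur was settled by Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ15}: every automorphism of $\bar\Q$ other than the identity and complex conjugation changes the fundamental group of some surface.

With $\ell$-adic coefficients, \'etale theory gives invariance results, both for cohomology and for Malcev completions relative to bounded representations (see \cite{Pri11}). With real coefficients, the known results point the other way. Answering a question of Grothendieck, Charles \cite{Cha09} constructed conjugate varieties with non-isomorphic real cohomology algebras, and Schreieder \cite{Sch14} gave simply connected examples. For abstract groups, Jaikin-Zapirain and Lubotzky \cite{JL24} showed that the profinite completion does not determine the Bohr compactification; Bohr compactifications of arithmetic groups are described in \cite{Bek23}. These results leave open which automorphisms of $\CC$ preserve the real completions of fundamental groups.

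Our main tool is the non-abelian Hodge theory of Corlette and Simpson \cite{Cor88,Sim92}. In particular, Simpson observed that changing the sign of the Higgs field acts as a Cartan involution on the pro-reductive completion. The unipotent radical is controlled by formality, proved in increasing generality in \cite{DGMS75,Sim92,KPT08,Pri08}.

\subsection*{Main results}

Write $\palg(X,x)$ for the real pro-algebraic completion of $\pi_1(X,x)$, and $\pred(X,x)$ and $\pun(X,x)$ for its maximal pro-reductive and pro-unipotent quotients.

\begin{thm*}[Thm.~\ref{thm:alg}, Thm.~\ref{thm:malcev}]
For $\sigma\in\Aut(\CC)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma$ fixes every totally real algebraic number.
\item[(ii)] There are isomorphisms $\palg(X,x)\simeq\palg(X^\sigma,x^\sigma)$, natural in the pointed smooth projective variety $(X,x)$, which lift the canonical isomorphisms of \'etale fundamental groups.
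\item[(iii)] For every smooth projective surface $X$, we have $\pun(X)\simeq\pun(X^\sigma)$.
\end{enumerate}
\end{thm*}

The main implication is that (i) implies (ii). It concerns all real local systems at once, with no assumption of unipotence, rigidity or geometric origin. For semisimple local systems on a single variety, a weaker hypothesis suffices:

\begin{thm*}[Thm.~\ref{thm:red}, Thm.~\ref{thm:bohr}]
For $\sigma\in\Aut(\CC)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma$ either fixes all roots of unity or inverts all of them.
\item[(ii)] For every smooth projective variety $X$, we have $\pred(X)\simeq\pred(X^\sigma)$.
\item[(iii)] For every smooth projective surface $X$, the groups $\pi_1(X)$ and $\pi_1(X^\sigma)$ have isomorphic Bohr compactifications.
\end{enumerate}
\end{thm*}

Here is how the isomorphisms are found. We break the algebra of matrix coefficients of semisimple local systems, and the associated cohomology algebra, into finite-dimensional isotypic pieces. The structure maps become a family of tensors. Through Higgs bundles, the family attached to $X^\sigma$ is the $\sigma$-conjugate of the family attached to $X$. Each of these families carries a positive antilinear symmetry. This symmetry is transcendental, but it permutes the pieces by duality, which is an algebraic operation. As a result, every complete contraction of the tensors lies in a CM field. Positivity then shows that the contractions determine the family together with its real structure.

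Combining the first theorem with \cite{GJ15}, we obtain:

\begin{cor*}[Cor.~\ref{cor:schematic}, Cor.~\ref{cor:pairs}]
If $\sigma$ fixes every totally real algebraic number, then $X$ and $X^\sigma$ have equivalent real schematic homotopy types. There are such pairs with $\pi_1(X)\not\simeq\pi_1(X^\sigma)$.
\end{cor*}

\subsection*{Related and future work}

The mechanism by which positivity at all embeddings produces CM fields is classical. A close precedent is the fact that the Hodge numbers of a motive with coefficients depend only on the CM part of the base field \cite{PT15}. Our examples for the Malcev completion are fibres of sum maps, as in the work of Dimca--Papadima--Suciu \cite{DPS09}. The idea of reading endomorphisms and then a CM type off cup products comes from Voisin \cite{Voi04} and Charles \cite{Cha09}. Our examples for the Bohr compactification use superrigidity, as in \cite{MS10}.

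The isomorphisms that we construct are obtained by compactness and are not canonical. We do not treat open varieties, nor completions over $\Q$.

\subsection*{Structure of the paper}

Section~\ref{sec:higgs} introduces the two algebras and their positive symmetry. Section~\ref{sec:formal} recalls how they determine the category of all real local systems. The comparison theorems are proved in Section~\ref{sec:comp}, and their hypotheses are shown to be necessary in Section~\ref{sec:sharp}. Section~\ref{sec:appl} collects some consequences. The invariant theory that we need is in Appendix~\ref{sec:app}.

\section*{Notation and conventions}
\addcontentsline{toc}{section}{Notation and conventions}

\subsection*{Fields and varieties}
\begin{itemize}
\item $\Qtr\subset\R$ is the field of totally real algebraic numbers, $\Qcm:=\Qtr(i)$, and $\Qab\subset\CC$ is the field generated by the roots of unity.
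\item A \emph{variety} is a smooth, connected, projective complex variety. We use GAGA without comment.
\item For $\sigma\in\Aut(\CC)$, a superscript $\sigma$ denotes base change along $\sigma$.
\item If $c$ is complex conjugation, then $X^c$ is naturally homeomorphic to $X$, and this homeomorphism induces the canonical isomorphism of \'etale fundamental groups.
\end{itemize}

\subsection*{Local systems and completions}
\begin{itemize}
\item $\Loc_\R(X)$ is the category of local systems of finite-dimensional real vector spaces. Its Tannaka dual at $x$ is $\palg(X,x)$. We drop $x$ when only the isomorphism class matters.
\item $\Bohr(X)$ is the Bohr compactification of $\pi_1(X)$. Compact linear groups are real algebraic, so $\Bohr(X)$ is the limit of the groups $G(\R)$, where $G$ runs over the algebraic quotients of $\pred(X)$ with $G(\R)$ compact.
\item Reductive groups are allowed to be disconnected.
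\end{itemize}

\section{Semisimple local systems and Higgs bundles}\label{sec:higgs}

In this section we encode the semisimple local systems on a variety, and their cohomology, in two complex algebras. We then describe the real structure of these algebras in terms of a positive Hermitian form.

Throughout, $(X,x)$ is a pointed variety of dimension $d$. We fix an ample line bundle on $X$ and a K\"ahler form $\omega$ representing its first Chern class.

\subsection{Recollections on harmonic bundles}

\begin{thm}[{\cite{Cor88}, \cite[\S\S1--2]{Sim92}}]\label{thm:simpson}
Let $V$ be a semisimple complex local system on $X$, with flat bundle $(E,D)$.
\begin{enumerate}
\item The bundle $E$ has a harmonic metric $K$. It gives a decomposition
\[
D=D'+D'',\qquad D'=\partial+\theta^\dagger,\qquad D''=\bar\partial+\theta,
\]
where $\partial+\bar\partial$ is a unitary connection and $\theta$ is an $\End(E)$-valued $(1,0)$-form with adjoint $\theta^\dagger$. The operators $D'$ and $D''$ do not depend on $K$.
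\item The functor $V\mapsto(E,\bar\partial,\theta)$ is a tensor equivalence onto the category of polystable Higgs bundles with vanishing rational Chern classes. It commutes with inverse images and with fibres. Unitary local systems correspond to $\theta=0$.
\item The Laplacians of $D$, $D'$ and $D''$ are proportional and commute with $\omega\wedge-$. The $D'D''$-lemma and the hard Lefschetz theorem hold.
\item Harmonic forms identify $H^n(X,V)$ with the hypercohomology $\mathbb H^n(X,(E\otimes\Omega_X^\bullet,\theta))$, compatibly with morphisms, cup products and inverse images.
\end{enumerate}
\end{thm}

\begin{nota}
We write $V^-$ for the local system corresponding to $(E,-\theta)$; the metric $K$ is harmonic for it as well. For $\sigma\in\Aut(\CC)$, we write $V^\sigma$ for the local system on $X^\sigma$ corresponding to $(E^\sigma,\theta^\sigma)$.
\end{nota}

The second definition makes sense because polystability and the vanishing of rational Chern classes are preserved by conjugation.

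\subsection{Matrix coefficients and twisted cohomology}

\begin{constr}\label{constr:algebras}
Let $\lambda$ be the isomorphism class of a simple complex local system $V$. By Schur's lemma, the finite-dimensional spaces
\[
\cO_\lambda:=V_x^\vee\otimes V_x,\qquad \cH^n_\lambda:=V_x^\vee\otimes H^n(X,V)
\]
depend only on $\lambda$, up to canonical isomorphism. Set
\[
\cO(X):=\bigoplus_\lambda\cO_\lambda,\qquad \cH(X):=\bigoplus_{\lambda,n}\cH^n_\lambda .
\]
Let $V$ be semisimple, and let $\xi\in V_x^\vee$, $v\in V_x$ and $\alpha\in H^n(X,V)$. Decomposing $V$ into simple summands, we obtain elements $[V,\xi,v]\in\cO(X)$ and $[V,\xi,\alpha]\in\cH(X)$.

Tensor product makes $\cO(X)$ the Hopf algebra of matrix coefficients of semisimple representations of $\pi_1(X,x)$. Cup product makes $\cH(X)$ a graded-commutative algebra. It has the coaction
\[
[V,\xi,\alpha]\mapsto\sum_j[V,\xi,e_j]\otimes[V,e_j^\vee,\alpha],
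\]
where $(e_j)$ is a basis of $V_x$. Both algebras are contravariant in $(X,x)$.

The pair $(\cO(X),\cH(X))$ has two natural involutions respecting all this structure.
\begin{itemize}
\item The antilinear involution $\kappa$ is induced by $V\mapsto\bar V$. Its fixed algebra $\cO(X)^\kappa$ is the coordinate ring of $\pred(X,x)$.
\item The linear involution $C$ is induced by $V\mapsto V^-$. On fibres we use the identity of $E_x$. On cohomology we use the isomorphism $(E\otimes\Omega^\bullet_X,\theta)\to(E\otimes\Omega^\bullet_X,-\theta)$ given by $(-1)^p$ in degree $p$.\qed
\end{itemize}
\end{constr}

\begin{constr}\label{constr:pairing}
For $f,g\in\cO(X)$, let $b(f,g)\in\CC$ be the component of $fg$ along the trivial local system.

Let $\ell:=2\pi i[\omega]\in H^1(X,\Omega^1_X)\subset\cH(X)$. Up to a universal sign, this is the image of the chosen line bundle under $d\log$. The space $\cH^{2d}(X)=H^{2d}(X,\CC)$ is a line; normalize $\tr\colon\cH^{2d}(X)\to\CC$ by $\tr(\ell^d)=1$. Let $\alpha=\sum_r\ell^r\alpha_r$ and $\beta=\sum_r\ell^r\beta_r$ be the Lefschetz decompositions of two elements of degree $n$. We set
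\[
b(\alpha,\beta):=\sum_r(-1)^{m_r(m_r+1)/2}\tr\bigl(\alpha_r\beta_r\ell^{d-m_r}\bigr),\qquad m_r:=n-2r.\tag*{\qed}
\]
\end{constr}

\begin{rem}\label{rem:algebraic}
By Theorem~\ref{thm:simpson}, everything in these two constructions except $\kappa$ is defined algebraically in terms of Higgs bundles. Hence each $\sigma\in\Aut(\CC)$ induces $\sigma$-semilinear bijections
\[
\cO(X)\to\cO(X^\sigma),\qquad\cH(X)\to\cH(X^\sigma).
\]
They respect the algebra structures, the comultiplication, the counit, the coaction, $C$, $b$ and inverse images. They send the pieces indexed by $V$ to those indexed by $V^\sigma$.

A locally constant function $\varphi\colon\pet(X,x)\to\Q$ is an element of $\cO(X)$, fixed by $\kappa$ and by $C$. It is a rational combination of matrix coefficients of Higgs bundles $(p_*\cO_Y,0)$, with $p\colon Y\to X$ finite \'etale, taken in the basis given by $p^{-1}(x)$. Its image in $\cO(X^\sigma)$ is therefore the corresponding function on $\pet(X^\sigma,x^\sigma)$.
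\end{rem}

\subsection{The positive conjugation}

\begin{prop}\label{prop:positive}
The antilinear automorphism $J:=C\kappa$ has the following properties:
\begin{enumerate}
\item It maps $\cO_\lambda$ onto $\cO_{\lambda^\vee}$ and $\cH^n_\lambda$ onto $\cH^n_{\lambda^\vee}$, where $\lambda^\vee$ is the dual class.
\item We have $JCJ^{-1}=C$ on $\cO(X)$, and $JCJ^{-1}=(-1)^nC$ on $\cH^n(X)$.
\item We have $b(Ju,Jv)=\overline{b(u,v)}$.
\item On each $\cO_\lambda$ and each $\cH^n_\lambda$, the form $(u,v)\mapsto b(u,Jv)$ is Hermitian and positive definite.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be simple, with harmonic metric $K$. Write $v\mapsto v^\sharp:=K(-,v)$ for the antilinear map $E\to E^\vee$. We use the same symbol for its analogue on $E^\vee$, and we extend it to $E$-valued forms by conjugating the form.

Complex conjugation exchanges $D'$ and $D''$. In particular, the Higgs field of $\bar V$ is the conjugate of $\theta^\dagger$. The linear isomorphism $\bar E\to E^\vee$ given by $\sharp$ respects the unitary connections and carries this field to the transpose $\theta^t$. The Higgs field of $V^\vee$ is $-\theta^t$. So $\sharp$ identifies $\bar V$ with $(V^\vee)^-$.

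Let $\alpha=\sum\alpha^{p,q}$ be a harmonic $n$-form. As $(\alpha^{p,q})^\sharp$ has type $(q,p)$, we obtain
\begin{equation}\label{eq:J}
J[V,\xi,v]=[V^\vee,\xi^\sharp,v^\sharp],\qquad
J[V,\xi,\alpha]=\Bigl[V^\vee,\xi^\sharp,\sum(-1)^q(\alpha^{p,q})^\sharp\Bigr].
\end{equation}
This proves (1). The operator $\kappa C$ is given by the same formulas with $(-1)^p$ in place of $(-1)^q$. Thus $\kappa C=C\kappa$ on $\cO(X)$ and $\kappa C=(-1)^nC\kappa$ on $\cH^n(X)$, which proves (2). Both $\kappa$ and $C$ send $\ell$ to $-\ell$. So $J$ is a multiplicative map fixing $1$ and $\ell$, which proves (3).

Let $s$ be the rank of $V$. The trivial local system occurs once in $V\otimes V^\vee$, with inclusion the coevaluation and projection $s^{-1}\ev$. Hence
\[
b\bigl([V,\xi,v],J[V,\xi',v']\bigr)=s^{-1}K(\xi,\xi')K(v,v'),
\]
which proves (4) for $\cO_\lambda$.

For $\cH^n_\lambda$, it suffices to treat primitive classes, say of degree $m$. Let $\alpha,\beta$ be harmonic representatives of two such classes. The form $\omega^{d-m+1}\wedge\alpha$ is harmonic and exact, hence zero. So every $\alpha^{p,q}$ is pointwise primitive, and likewise for $\beta$. We use \eqref{eq:J} and the identity
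\[
(-1)^{m(m+1)/2}\,i^{-m}(-1)^q=(-1)^{m(m-1)/2}\,i^{p-q}.
\]
They show that $b([V,\xi,\alpha],J[V,\xi',\beta])$ equals, up to a positive constant,
\[
K(\xi,\xi')\sum_{p+q=m}(-1)^{m(m-1)/2}\,i^{p-q}\int_X\ev\bigl(\alpha^{p,q}\wedge(\beta^{p,q})^\sharp\bigr)\wedge\omega^{d-m}.
\]
The mixed terms have disappeared for reasons of type. By the pointwise Hodge--Riemann relations, the sum is $(d-m)!$ times the $L^2$ inner product of $\alpha$ and $\beta$.
\end{proof}

\section{Recollections on formality}\label{sec:formal}

We recall how the real algebras $\cO(X)^\kappa$ and $\cH(X)^\kappa$ determine all real local systems. The argument is that of \cite[\S3]{Sim92}, in the real form of \cite[Thm.~5.5]{Pri08}. We include it because we need naturality in the pointed variety.

Throughout, we write $R:=\pred(X,x)$.

\begin{constr}
Let $B$ be a commutative differential graded $\R$-algebra in non-negative degrees. Suppose given an algebraic $R$-action on $B$ and an equivariant morphism $B\to\cO(X)^\kappa$. We define a category $\mathsf C(B)$.
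\begin{itemize}
\item An object is a pair $(W,\eta)$. Here $W$ is a finite-dimensional representation of $R$, and $\eta\in(B^1\otimes\End W)^R$ satisfies $d\eta+\eta^2=0$ and strictly lowers some finite filtration of $W$ by subrepresentations.
\item The morphisms $(W,\eta)\to(W',\eta')$ are the $0$-cocycles of the complex $(B\otimes\Hom(W,W'))^R$, with differential twisted by $\eta$ and $\eta'$.
\end{itemize}
This is a tensor category. The morphism $B\to\cO(X)^\kappa$ makes $(W,\eta)\mapsto(\cO(X)^\kappa\otimes W)^R=W$ a tensor functor to vector spaces.\qed
\end{constr}

\begin{lem}\label{lem:qis}
An equivariant quasi-isomorphism $B\to B'$ over $\cO(X)^\kappa$ induces quasi-isomorphisms of all the twisted complexes, and an equivalence $\mathsf C(B)\to\mathsf C(B')$.
\end{lem}

\begin{proof}
The twisted complexes have finite filtrations whose graded pieces are untwisted. Taking $R$-invariants is exact, so the first claim follows, and with it full faithfulness.

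An object of $\mathsf C(B')$ is built from objects $(W,0)$ by successive extensions. Each extension is given by a $1$-cocycle in a twisted complex, and its isomorphism class depends only on the class of that cocycle. These classes lift to $B$ by the first claim. Essential surjectivity follows by induction on the length of the filtration.
\end{proof}

We regard $\cH(X)^\kappa$ as such an algebra, with zero differential. Its degree $0$ part is $\R$, which maps to $\cO(X)^\kappa$ by the unit.

\begin{prop}\label{prop:formal}
There is a tensor equivalence $\Loc_\R(X)\simeq\mathsf C(\cH(X)^\kappa)$, compatible with fibre functors, with cohomology, and with inverse images along pointed morphisms. It sends a semisimple local system $W$ to $(W_x,0)$.
\end{prop}

\begin{proof}
Let $A$ be the real part of $\bigoplus_\lambda V_x^\vee\otimes A^\bullet(X,V)$, where $A^\bullet$ denotes smooth forms. Evaluation at $x$ maps $A$ to $\cO(X)^\kappa$. For a semisimple real local system $W$, we have $(A\otimes W_x)^R=A^\bullet(X,W)$. Sending $(W_x,\eta)$ to the flat connection $D+\eta$ therefore gives a fully faithful functor $\mathsf C(A)\to\Loc_\R(X)$. It is essentially surjective, since a Jordan--H\"older filtration of a flat bundle has a smooth splitting.

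The operator $D^c:=i(D''-D')$ is a real, equivariant derivation of $A$. By the $D'D''$-lemma, the maps
\[
(A,D)\longleftarrow(\ker D^c,D)\longrightarrow\bigl(H(A,D^c),0\bigr)
\]
are quasi-isomorphisms. They identify the right-hand side with $\cH(X)^\kappa$. The middle term is $\R$ in degree $0$, so both maps lie over $\cO(X)^\kappa$. They are natural in $(X,x)$ by Theorem~\ref{thm:simpson}. We conclude by Lemma~\ref{lem:qis}.
\end{proof}

\section{The comparison theorems}\label{sec:comp}

We now replace the semilinear maps of Remark~\ref{rem:algebraic} by linear maps commuting with $\kappa$. We use the language of tensor systems from Appendix~\ref{sec:app}.

\subsection{Construction of the tensor system}

\begin{constr}\label{constr:system}
Choose one pointed variety in each isomorphism class, and an ample line bundle on each. Let $T$ be the following tensor system. Its spaces are the pieces $\cO_\lambda$ and $\cH^n_\lambda$ of all these varieties. Its pairings are given by $b$. Its tensors are the components, between all tuples of pieces, of:
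\begin{itemize}
\item the multiplications and units of $\cO(X)$ and $\cH(X)$;
\item the comultiplications, counits and coactions;
\item the involutions $C$;
\item the inverse images along all pointed morphisms;
\item the locally constant functions $\pet(X,x)\to\Q$, viewed as maps $\CC\to\cO(X)$.
\end{itemize}
The involution on labels replaces each $\lambda$ by $\lambda^\vee$. The sign is $(-1)^n$ for the components of $C$ on $\cH^n$, and $+1$ otherwise.\qed
\end{constr}

\begin{lem}\label{lem:conj}
For every $\sigma\in\Aut(\CC)$, the system $T^\sigma$ has a positive conjugation.
\end{lem}

\begin{proof}
By Remark~\ref{rem:algebraic}, $T^\sigma$ is the system attached to the conjugate varieties, relabelled by $V\mapsto V^\sigma$. The relabelling commutes with duality. By Proposition~\ref{prop:positive}, the operators $J$ of the conjugate varieties form a positive conjugation.
\end{proof}

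\subsection{Comparison of pro-algebraic completions}

\begin{prop}\label{prop:algebras}
Suppose that $\sigma$ fixes $\Qtr$. Then there are isomorphisms
\[
\cO(X)^\kappa\simeq\cO(X^\sigma)^\kappa,\qquad\cH(X)^\kappa\simeq\cH(X^\sigma)^\kappa
\]
of real Hopf algebras and of graded comodule algebras. They are natural in $(X,x)$, and the first extends the canonical identification of locally constant functions on \'etale fundamental groups.
\end{prop}

\begin{proof}
The statement holds for complex conjugation. Composing with it if necessary, we may assume that $\sigma$ fixes $\Qcm$.

By Lemmas~\ref{lem:conj} and~\ref{lem:cm}, every contraction of $T$ has its value in $\Qcm$. So $T$ and $T^\sigma$ have the same contraction values. By Proposition~\ref{prop:separate}, there is an isomorphism $T\to T^\sigma$ commuting with $J$. Summing over the pieces gives $\CC$-linear isomorphisms $\cO(X)\to\cO(X^\sigma)$ and $\cH(X)\to\cH(X^\sigma)$ which respect all the maps listed in Construction~\ref{constr:system}. They commute with $C$ and $J$, hence with $\kappa=CJ$. We take fixed points of $\kappa$.

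Naturality allows us to extend these isomorphisms from the chosen representatives to all pointed varieties.
\end{proof}

\begin{thm}\label{thm:alg}
Suppose that $\sigma$ fixes $\Qtr$. Then there are $\R$-linear tensor equivalences $\Loc_\R(X)\simeq\Loc_\R(X^\sigma)$, compatible with fibres at the base points, with cohomology, and with inverse images along pointed morphisms. They induce natural isomorphisms
\[
\palg(X,x)\simeq\palg(X^\sigma,x^\sigma)
\]
lifting the canonical isomorphisms of \'etale fundamental groups.
\end{thm}

\begin{proof}
Proposition~\ref{prop:algebras} identifies $\mathsf C(\cH(X)^\kappa)$ with $\mathsf C(\cH(X^\sigma)^\kappa)$, naturally in $(X,x)$. We apply Proposition~\ref{prop:formal} to both sides. On semisimple objects, the resulting equivalence is given by the isomorphism of Hopf algebras. This proves the last assertion.
\end{proof}

\subsection{Comparison of pro-reductive completions}

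If we keep only the Hopf algebra of one variety, the contraction values lie in a smaller field.

\begin{lem}\label{lem:cyclotomic}
Let $G$ be a complex reductive group, and let $\gamma$ be an automorphism of $G$ with $\gamma^2=1$. Then $G$ has a model over $\Qab$ for which $\gamma$, all connected components, and all irreducible characters are defined over $\Qab$.
\end{lem}

\begin{proof}
Put $\tilde G:=G\rtimes\Z/2$, where the generator, also written $\gamma$, acts by $\gamma$. Every semisimple element of $\tilde G$ normalizes a Borel subgroup of $G^0$ together with a maximal torus in it \cite[Thm.~7.5]{Ste68}. Choose such a pair $(B,S)$ for $\gamma$, and let $N\subset\tilde G$ be its normalizer. Then $N\cap G^0=S$ and $N/S=\pi_0(\tilde G)$.

Let $S_t$ be the torsion subgroup of $S$. The group $S/S_t$ is uniquely divisible, so finite groups have no higher cohomology with coefficients in it. Thus the extension $N/S_t$ of $\pi_0(\tilde G)$ splits, and the splitting can be chosen to contain $\gamma$. Let $N'\subset N$ be its preimage. This group is locally finite and Zariski dense in $N$. Write $N'=S_tF$, with $F$ a finite subgroup containing $\gamma$.

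The choices of root vectors for the simple roots, taken modulo roots of unity, form a torsor under a uniquely divisible group. So $F$ has a fixed point on it: some pinning is permuted by $F$ up to roots of unity. Give $G^0$ the split $\Qab$-model defined by this pinning. The group $F$ then acts by automorphisms defined over $\Qab$, and all points of $S_t$ are rational. Since $\tilde G$ is the quotient of $G^0\rtimes F$ by the antidiagonal copy of $F\cap G^0\subset S_t$, it inherits a model in which all points of $N'$ are rational. This takes care of $\gamma$ and of the components.

Let $\psi$ be an irreducible character of $G$, and let $\tau\in\Aut(\CC/\Qab)$. The points of $N'\cap G$ are rational and of finite order, so $\psi$ and its conjugate $\psi^\tau$ agree on them. They therefore agree on $N\cap G$, and so on all semisimple elements. The value of a character depends only on the semisimple part of its argument. Hence $\psi^\tau=\psi$.
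\end{proof}

\begin{thm}\label{thm:red}
Suppose that $\sigma$ fixes all roots of unity or inverts all of them. Then, for every pointed variety, there is an isomorphism $\pred(X,x)\simeq\pred(X^\sigma,x^\sigma)$ lifting the canonical isomorphism of \'etale fundamental groups. In particular, $\Bohr(X)\simeq\Bohr(X^\sigma)$.
\end{thm}

\begin{proof}
We may assume that $\sigma$ fixes $\Qab$. Let $T_0$ be the subsystem of $T$ formed by the pieces of $\cO(X)$, with the Hopf algebra maps, $C$, and the functions on $\pet(X,x)$. We omit all inverse images.

A contraction of $T_0$ involves finitely many pieces and functions. It can thus be computed in the coordinate ring of a $C$-stable reductive quotient $G$ of $\pred(X,x)_\CC$. Take the model of $G$ given by Lemma~\ref{lem:cyclotomic}. Each piece is the smallest subcoalgebra containing an irreducible character, so it is defined over $\Qab$. The same then holds for all the tensors and pairings involved. Hence the value of the contraction lies in $\Qab$.

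It follows that $T_0$ and $T_0^\sigma$ have the same contraction values. We conclude as in the proof of Proposition~\ref{prop:algebras}.
\end{proof}

\section{Necessity of the hypotheses}\label{sec:sharp}

In this section we construct varieties showing that neither comparison theorem holds for any further $\sigma$. By the Lefschetz hyperplane theorem, examples of higher dimension yield examples among surfaces.

\subsection{Malcev completions}

\begin{thm}\label{thm:malcev}
If $\sigma$ does not fix $\Qtr$, there is a surface $X$ with $\pun(X)\not\simeq\pun(X^\sigma)$.
\end{thm}

We first study fibres of sum maps. Let $A$ be an abelian variety of dimension $g\geq2$. Let $C_1,C_2,\dots\subset A$ be smooth curves, each a complete intersection of ample divisors. The maps $\pi_1(C_j)\to\pi_1(A)$ are then surjective.

\begin{lem}\label{lem:sum}
The sum map $C_1\times\dots\times C_s\to A$ is surjective if $s\geq g$. It has connected fibres if $s\geq g+1$.
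\end{lem}

\begin{proof}
A non-zero holomorphic $1$-form on $A$ has finitely many zeros on each $C_j$. A point of the product is critical exactly when some such form vanishes at all its coordinates. So the critical locus has dimension at most $g-1$, which gives the first claim.

If $s\geq g+1$, the critical locus contains no divisor. The finite part of the Stein factorization is then unramified in codimension one, and hence \'etale by purity. It is trivial because the sum map is surjective on fundamental groups.
\end{proof}

Let $r\geq2g+2$ be even, and let $X\subset C_1\times\dots\times C_r$ be the fibre of the sum map over a regular value. By Lemma~\ref{lem:sum}, $X$ is a variety, it surjects onto the product of any $r-g$ factors, and the projections $p_j\colon X\to C_j$ have connected fibres.

\begin{lem}\label{lem:fibre}
The following hold:
\begin{enumerate}
\item The sequence $0\to H^1(A,\R)\to\bigoplus_jH^1(C_j,\R)\to H^1(X,\R)\to0$ is exact.
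\item Every surjection with connected fibres from $X$ to a curve of genus at least $2$ is isomorphic to some $p_j$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to work with holomorphic $1$-forms. Put $\Omega:=\bigoplus_jH^0(C_j,\Omega^1)$, and let $\Omega_A\subset\Omega$ be the diagonal copy of $H^0(A,\Omega^1)$. At each point of $X$, the space $\Omega_A$ maps isomorphically onto the conormal space.

We start with surjectivity. Let $P$ and $P'$ be the products of the first and of the last $r/2$ curves, so that $X=P\times_AP'$. Over a dense open subset of $A$, both maps are smooth with connected fibres. A holomorphic $1$-form on $X$ restricts to monodromy-invariant classes on these fibres. By the theorem on invariant cycles \cite[4.1.1]{Del71}, these classes come from holomorphic forms on $P$ and $P'$. After subtracting them, we have a form vanishing on the general fibres of $X\to A$. It is the inverse image of a form on a dense open subset of $A$. The latter extends to $A$, since it is a multiple of the trace of a holomorphic form on a smooth multisection. So $\Omega\to H^0(X,\Omega^1)$ is onto.

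Next, let $W\subset\Omega$ contain $\Omega_A$ with codimension $k\in\{1,2\}$. Suppose that $\bigwedge^k(W/\Omega_A)$ maps to zero in $H^0(X,\Omega^k)$. Evaluation of the $j$-th component at a point of $C_j$ is a linear form on $W$, defined up to a scalar. Let $U_j\subset W^\vee$ be the span of these linear forms. We have $\dim U_j\geq g$ and $\sum_jU_j=W^\vee$.

By hypothesis, the $r$ linear forms attached to a point of $X$ never span $W^\vee$. Any $g+k$ coordinates of a point of $X$ can be prescribed freely. By multilinearity of the determinant, $W^\vee$ therefore has no basis whose members are taken from distinct $U_j$. Rado's theorem \cite{Rad42} (see also \cite[\S11.2]{Oxl11}) says that the largest number of independent vectors taken from distinct $U_j$ is
\[
\min_{I\subset\{1,\dots,r\}}\Bigl(\dim\sum_{j\in I}U_j+r-|I|\Bigr).
\]
So the expression in brackets is less than $g+k$ for some $I$. This set is neither empty nor everything. It follows that $k=2$, that $I$ omits exactly one index $j_0$, and that $\sum_{j\in I}U_j$ has dimension $g$. The annihilator of this sum is a plane in $H^0(C_{j_0},\Omega^1)$, complementary to $\Omega_A$ in $W$.

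The impossibility of $k=1$ completes the proof of (1). For (2), apply the case $k=2$ to two independent forms coming from the target curve. They also come from $C_{j_0}$, so the given map and $p_{j_0}$ have the same general fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:malcev}]
We first choose $A$. Let $F\subset\R$ be a totally real Galois number field of degree at least $3$ on which $\sigma$ acts non-trivially, and put $E:=F(i)$. A CM type of $E$ is described by a sign $\epsilon(v)$ for each $v\colon F\to\R$: it contains the extension of $v$ sending $i$ to $\epsilon(v)i$. Take $\epsilon(v)=1$ for the inclusion and $\epsilon(v)=-1$ otherwise. Let $B$ be an abelian variety with complex multiplication by $E$, acting on $H^0(B,\Omega^1)$ through this type. Set $A:=B^2$. The sign function $\epsilon^\sigma$ of $B^\sigma$ takes its exceptional value at $\sigma|_F$. Since $[F:\Q]\geq3$, we have
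\begin{equation}\label{eq:types}
\epsilon^\sigma\neq\pm\epsilon .
\end{equation}

We now choose the curves. Put $H:=H^1(A,\Q)$, a two-dimensional $E$-vector space. The complex structure $I$ of $H_\R$ acts on $H\otimes_{F,v}\R$ as $\epsilon(v)i$. The alternating forms $\phi$ on $H$ with $\phi(ey,z)=\phi(y,\bar ez)$ for $e\in E$ make up a $\Q$-vector space of dimension $m=2g$. They are all $I$-invariant. Those with $\phi(Iy,y)>0$ for $y\neq0$ form a non-empty open cone. Choose a basis $\phi_1,\dots,\phi_m$ inside this cone. Set $r:=2m+2$, and
\[
\phi_{m+1}:=\phi_1+\dots+\phi_m,\qquad\phi_j:=\phi_1\quad(m+1<j\leq r).
\]
Up to sign, the inverse of $\phi_j$ is a rational ample class on $A$. Let $C_j$ be a smooth complete intersection of $g-1$ divisors whose classes are multiples of it. Then $\phi_j(y,z)=c_j\int_{C_j}y\wedge z$ for some $c_j\in\Q_{>0}$. We choose the $C_j$ with pairwise distinct genera, and we let $X$ be as in Lemma~\ref{lem:fibre}.

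Write $\phi_j(y,z)=\phi_1(a_jy,z)$, with $a_j\in\End_E(H)=M_2(E)$. The $a_j$ span the self-adjoint operators of a Hermitian form on $E^2$. Working in an orthogonal basis, one sees that they generate $M_2(E)$ as a $\Q$-algebra. Define $\phi_j^\sigma$ on $H^1(A^\sigma,\Q)$ using $C_j^\sigma$ and the same constant $c_j$. The elements of $M_2(E)$ are rational endomorphisms of $A$. So comparison with $\ell$-adic cohomology shows that the $\phi^\sigma_j$ satisfy the same linear relation, and are related to $\phi_1^\sigma$ by the same $a_j$.

Suppose that $\pun(X)\simeq\pun(X^\sigma)$. The first two graded pieces of the lower central series of $\pun(X)$ are dual to $H^1(X,\R)$ and to the kernel of $\bigwedge^2H^1(X,\R)\to H^2(X,\R)$ \cite{Sul75}. We thus get an isomorphism $u\colon H^1(X,\R)\to H^1(X^\sigma,\R)$ preserving these kernels.

By Catanese's theorem \cite[Thm.~1.10]{Cat91}, any two independent classes in $H^1(X,\CC)$ with zero cup product come from a fibration onto a curve of genus at least $2$. By Lemma~\ref{lem:fibre}, the classes occurring in such pairs are exactly the non-zero elements of the subspaces $p_j^*H^1(C_j,\CC)$. These subspaces meet pairwise in zero and have distinct dimensions. The same holds for $X^\sigma$. Hence $u$ restricts to isomorphisms $u_j\colon H^1(C_j,\R)\to H^1(C_j^\sigma,\R)$. As $p_j^*$ is injective on $H^2$, each $u_j$ multiplies the intersection form by some $\mu_j\in\R^\times$.

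By Lemma~\ref{lem:fibre}(1), $\bigoplus_ju_j$ restricts to an isomorphism $u_A\colon H^1(A,\R)\to H^1(A^\sigma,\R)$, with $u_A^*\phi_j^\sigma=\mu_j\phi_j$. The relation defining $\phi_{m+1}$ forces $\mu_1=\dots=\mu_m$. So $u_A$ commutes with $a_1,\dots,a_m$, and is therefore $E$-linear. Finally, let $y\in H\otimes_{F,v}\R$ be non-zero. The sign of $\phi_1(iy,y)$ is $\epsilon(v)$, and the sign of $\phi_1^\sigma(iu_Ay,u_Ay)$ is $\epsilon^\sigma(v)$. Thus $\epsilon^\sigma=\operatorname{sgn}(\mu_1)\,\epsilon$, contradicting \eqref{eq:types}.
\end{proof}

\subsection{Bohr compactifications}

\begin{thm}\label{thm:bohr}
If $\sigma$ neither fixes all roots of unity nor inverts all of them, there is a surface $X$ with $\Bohr(X)\not\simeq\Bohr(X^\sigma)$.
\end{thm}

Under this hypothesis there are an even integer $n\geq8$ and a primitive $n$-th root of unity $\zeta$ with $\sigma(\zeta)\neq\zeta^{\pm1}$. Put $E:=\Q(\zeta)$ and $F:=E\cap\R$. Choose an algebraic integer $a\in F$ which is positive, and whose images under all other embeddings of $F$ are negative. Let $h$ be the Hermitian form $\operatorname{diag}(1,\dots,1,a,a)$ on $E^n$. Set
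\[
\Gamma:=\mathrm U(h)\cap\GL_n(\Z[\zeta]).
\]
The determinant of an element of $\Gamma$ is a root of unity in $E$. We write $\det=\zeta^{o}$, with $o\colon\Gamma\to\Z/n$.

\begin{lem}\label{lem:superrigid}
Let $j\in\Z/n$. There is a unitary representation $\rho\colon\Gamma\to\GL_n(\CC)$ with $\det\rho=\zeta^{jo}$, and whose image has Zariski closure containing $\SL_n$, if and only if $j=\pm1$.
\end{lem}

\begin{proof}
For $j=\pm1$, take the inclusion $\Gamma\subset\GL_n(\CC)$ and its complex conjugate, and use Borel's density theorem.

Conversely, let $\rho$ be as in the statement. The $F$-group $\mathrm{SU}(h)$ is simply connected and absolutely almost simple, and it has real rank $2$ at some place. By Margulis superrigidity \cite[Ch.~VIII, Thm.~B]{Mar91}, $\rho$ agrees on a normal subgroup $\Gamma_0$ of finite index with an algebraic representation of
\[
(\operatorname{Res}_{F/\Q}\mathrm{SU}(h))_\CC=\prod_{v\colon F\to\R}\SL_n .
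\]
This representation has image $\SL_n$, so it is the standard representation of one factor or its dual. After a change of basis, $\rho$ thus agrees on $\Gamma_0$ with the representation $\rho_\iota$ given by an embedding $\iota\colon E\to\CC$.

The irreducible group $\rho_\iota(\Gamma_0)$ preserves both $\iota(h)$ and a definite form. So $\iota(h)$ is definite, which means that $\iota(\zeta)=\zeta^{\pm1}$. By Schur's lemma, $\rho=\rho_\iota\otimes\eta$ for a character $\eta$. The element $\gamma:=\operatorname{diag}(\zeta,1,\dots,1)$ has order $n$, so $\eta(\gamma)^n=1$. Hence $\zeta^j=\det\rho(\gamma)=\iota(\zeta)=\zeta^{\pm1}$.
\end{proof}

To turn this into an invariant of the Bohr compactification, we record the character $o$ as an outer action on a finite normal subgroup.

\begin{nota}
For a finitely generated group $\Lambda$, let $\mathcal U(\Lambda)$ be the complex Tannaka dual of its finite-dimensional unitary representations. It is the complexification of the Bohr compactification of $\Lambda$.

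Let $S:=\SL_2(\mathbb F_{2^n})$. This is a simple group, and $\Out(S)=\Z/n$ is generated by Frobenius. Let $G$ be an affine group scheme over $\CC$, and let $S'$ be a normal subgroup isomorphic to $S$. Since $\Out(S)$ is abelian, conjugation defines a canonical homomorphism $o_{S'}\colon G\to\Z/n$. For an $n$-th root of unity $z$, let $\nu(G,z)$ be the number of those $S'$ for which there is a representation $\rho\colon G\to\GL_n$ with image containing $\SL_n$ and with $\det\rho=z^{o_{S'}}$.
\end{nota}

By transport of structure, $\nu(G^\sigma,\sigma(z))=\nu(G,z)$. For $G=\mathcal U(\Lambda)$ these numbers are finite. Indeed, distinct subgroups $S'$ commute with each other, so they have distinct centralizers; and each centralizer is the kernel of one of finitely many homomorphisms $G\to\Aut(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:bohr}]
Let $\Gamma':=S\rtimes\Gamma$, where $\gamma\in\Gamma$ acts as the $o(\gamma)$-th power of Frobenius. Then $\mathcal U(\Gamma')=S\rtimes\mathcal U(\Gamma)$, and the centralizer of $S$ is $\ker(o)\subset\mathcal U(\Gamma)$. Every other normal subgroup isomorphic to $S$ lies in this centralizer. Conversely, a normal subgroup of $\mathcal U(\Gamma)$ isomorphic to $S$ is perfect, so it lies in $\ker(o)$ and is normal in $\mathcal U(\Gamma')$.

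A representation of $\mathcal U(\Gamma')$ in $\GL_n$ with image containing $\SL_n$ sends $S$ to scalars, and hence kills it. By Lemma~\ref{lem:superrigid}, we obtain
\[
\nu(\mathcal U(\Gamma'),\zeta^j)-\nu(\mathcal U(\Gamma),\zeta^j)=
\begin{cases}1&\text{if }j=\pm1,\\0&\text{otherwise.}\end{cases}
\]
So $\nu(\mathcal U(\Lambda),\sigma(\zeta))\neq\nu(\mathcal U(\Lambda),\zeta)$ for at least one $\Lambda\in\{\Gamma,\Gamma'\}$. For this group, $\mathcal U(\Lambda)^\sigma\not\simeq\mathcal U(\Lambda)$.

It remains to realize $\Lambda$ as a fundamental group. It acts properly discontinuously on the product $\mathcal D$ of the bounded symmetric domains attached to the indefinite places of $h$. The action is cocompact because $h$ is anisotropic. Let $\Lambda_0$ be a torsion-free normal subgroup of finite index. By Kodaira's theorem, $\Lambda_0\backslash\mathcal D$ is projective. Let $Z$ be a simply connected variety with a free action of $\Lambda/\Lambda_0$ \cite{Ser58}. Then $X:=\Lambda\backslash(\mathcal D\times Z)$ is a variety with fundamental group $\Lambda$.

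By Theorem~\ref{thm:simpson}(2), applied to Higgs bundles with $\theta=0$, we have $\mathcal U(\pi_1(X^\sigma))\simeq\mathcal U(\Lambda)^\sigma$. Hence $\Bohr(X^\sigma)\not\simeq\Bohr(X)$.
\end{proof}

\section{Applications and complements}\label{sec:appl}

The two equivalences stated in the Introduction are now proved, since $\palg$ determines $\pun$ and $\pred$ determines the Bohr compactification. We record some further consequences.

\begin{cor}\label{cor:schematic}
If $\sigma$ fixes $\Qtr$, then $X$ and $X^\sigma$ have equivalent real schematic homotopy types.
\end{cor}

\begin{proof}
The real schematic homotopy type of a manifold is determined by its pro-reductive fundamental group together with the quasi-isomorphism class of the equivariant algebra of forms \cite[Cor.~3.57, Prop.~4.50]{Pri08}. For a variety, this algebra is quasi-isomorphic to $\cH(X)^\kappa$, by the proof of Proposition~\ref{prop:formal}. Now apply Proposition~\ref{prop:algebras}.
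\end{proof}

\begin{cor}\label{cor:pairs}
There are conjugate surfaces with non-isomorphic fundamental groups whose real pro-algebraic completions are isomorphic, compatibly with an isomorphism of profinite completions, and whose real schematic homotopy types are equivalent.
\end{cor}

\begin{proof}
Choose $\sigma$ fixing $\Qcm$ but not $\bar\Q$. On $\bar\Q$ it is neither the identity nor complex conjugation, so \cite{GJ15} gives a surface with $\pi_1(X)\not\simeq\pi_1(X^\sigma)$. Theorem~\ref{thm:alg} and Corollary~\ref{cor:schematic} apply to it.
\end{proof}

\begin{cor}
Let $Y$ be smooth, projective and geometrically connected over a number field $k$. Up to equivalence, the tensor category of real local systems on $Y\times_{k,\iota}\CC$ depends only on the restriction of $\iota\colon k\to\CC$ to the maximal totally real subfield of $k$.
\end{cor}

\begin{proof}
Since $\Qtr$ is Galois over $\Q$, the fields $\iota(k)$ and $\Qtr$ are linearly disjoint over their intersection. Two embeddings with the same restriction therefore differ by an automorphism of $\CC$ fixing $\Qtr$.
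\end{proof}

For example, over $k=\Q(\sqrt[3]{2})$ the real and the non-real embeddings give equivalent categories.

\appendix

\section{Tensor systems with a positive conjugation}\label{sec:app}

This appendix contains the linear algebra used in Section~\ref{sec:comp}. It is independent of the rest of the paper.

\begin{defn}
A \emph{tensor system} $T$ consists of:
\begin{itemize}
\item finite-dimensional complex vector spaces $H_i$, indexed by a set with an involution $i\mapsto i^*$, and perfect pairings $b_i\colon H_i\otimes H_{i^*}\to\CC$;
\item linear maps $t_a$ between finite, possibly empty, tensor products of the $H_i$, indexed by a set with an involution $a\mapsto a^*$ and with signs $\varepsilon_a=\pm1$.
\end{itemize}
We require the source and target of $t_{a^*}$ to arise from those of $t_a$ by applying $*$ to each index. The labels, involutions, signs, and the indices of all sources and targets form the \emph{type} of $T$.

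A \emph{positive conjugation} is a family of antilinear bijections $J\colon H_i\to H_{i^*}$ such that
\[
Jt_aJ^{-1}=\varepsilon_at_{a^*},\qquad Jb_iJ^{-1}=b_{i^*},
\]
and such that $h_i(u,v):=b_i(u,Jv)$ is a positive definite Hermitian form. On the empty tensor product, $J$ is complex conjugation.
\end{defn}

A \emph{contraction} $N$ is a finite list of symbols $t_a$, $b_i$, $b_i^{-1}$, with a bijection matching each output to an input of the same index. It depends only on the type, and it has a value $N(T)\in\CC$ on every system of that type. Base change along $\tau\in\Aut(\CC)$ gives a system $T^\tau$ of the same type, with $N(T^\tau)=\tau(N(T))$.

\begin{lem}\label{lem:cm}
If $T^\tau$ has a positive conjugation for every $\tau\in\Aut(\CC)$, then $N(T)\in\Qcm$ for every contraction $N$.
\end{lem}

\begin{proof}
Let $N^*$ be obtained from $N$ by applying $*$ to all labels, and let $\varepsilon$ be the product of the signs occurring in $N$. Put $z:=N(T)$ and $z':=\varepsilon N^*(T)$. Transporting the contraction along the conjugation of $T^\tau$ gives $\overline{\tau(z)}=\tau(z')$ for every $\tau$.

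Hence all $\Aut(\CC)$-conjugates of $z+z'$ and of $i(z-z')$ are real. A transcendental number has non-real conjugates, so both numbers lie in $\Qtr$. Therefore $z\in\Qtr(i)$.
\end{proof}

\begin{prop}\label{prop:separate}
Let $T$ and $T'$ be tensor systems of the same type, with positive conjugations $J$ and $J'$. Suppose that $N(T)=N(T')$ for every contraction $N$. Then there are linear isomorphisms $u_i\colon H_i\to H_i'$ carrying all $t_a$ and $b_i$ to $t_a'$ and $b_i'$, and satisfying $uJ=J'u$.
\end{prop}

\begin{proof}
Contracting $b_i$ with $b_i^{-1}$ shows that $\dim H_i=\dim H_i'$. So the space $P$ of families of isometries $u_i\colon(H_i,h_i)\to(H_i',h_i')$ is non-empty, and it is compact by Tychonoff's theorem. Each $t_a$ and each $b_i$ imposes a closed condition on $P$. We claim that any finite set of these conditions can be satisfied.

Such a set involves finitely many spaces. Identify each $H_i$ with $H_i'$ by some isometry, and let $U$ be the product of their unitary groups. We obtain two tuples of tensors $w$ and $w'$ in one finite-dimensional representation of $U$. We have to show that they lie in the same orbit.

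Orbits of a compact group are separated by invariant real polynomials. These can be written as polynomials in the tensors and their adjoints. Since $U$ is Zariski dense in $\prod\GL(H_i)$, Weyl's first fundamental theorem \cite{Wey39} shows that the invariants are spanned by complete contractions of the tensors and their adjoints.

The adjoint $t_a^\dagger$ is characterized by $h(t_a^\dagger v,y)=h(v,t_ay)$. Substituting $z=Jy$, this reads
\[
b(t_a^\dagger v,z)=\varepsilon_a\,b(v,t_{a^*}z).
\]
So $t_a^\dagger$ is obtained from $\varepsilon_at_{a^*}$ by contracting with pairings and their inverses, according to a formula depending only on the type. The same holds for $b_i^\dagger$. Each of the spanning invariants therefore takes the values $\pm N(T)$ at $w$ and $\pm N(T')$ at $w'$, with the same sign and the same $N$. This proves the claim.

By compactness, some $u\in P$ satisfies all the conditions. For $v,y\in H_i$, we then have
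\[
b'(uv,uJy)=b(v,Jy)=h(v,y)=h'(uv,uy)=b'(uv,J'uy).
\]
Since $b'$ is perfect, $uJ=J'u$.
\end{proof}

\end{document}
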